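\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{Vol}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title[Positive mass theorem for ALE manifolds]{A positive mass theorem for ALE manifolds without the incompressible condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $k\geq 2$ there is a dimension $n_0(k)$ with the following property: if $n\geq n_0(k)$, every complete ALE $n$-manifold with nonnegative scalar curvature, whose group at infinity is non-trivial of order at most $k$, has positive mass. No incompressible, spin or K\"ahler condition is needed, and the other ends are arbitrary. In particular, the positive mass theorem holds for the end $\mathbf R^n/\mathbf Z_2$ in all large dimensions, which settles the high-dimensional version of a question of Chen, Liu, Shi and Zhu. As an application, we obtain the Shi--Tam inequality for fill-ins of the corresponding spherical space forms, and we compute the $\Lambda$-invariant of round real projective spaces of large odd dimension.
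\end{abstract}

\maketitle

\section{Introduction}

\subsection{ALE manifolds and the positive mass theorem}
Recall that a manifold is called \emph{asymptotically locally Euclidean} (ALE) if it has an end which approaches a flat cone $\mathbf R^n/\Gamma$. We write $\rho=|x|$ on $\mathbf R^n$. The notation $O_j(\rho^{-\mu})$ means that derivatives of order $i\leq j$ are $O(\rho^{-\mu-i})$.

\begin{definition}
Let $\Gamma\subset O(n)$ be a finite group acting freely on $\mathbf R^n-\{0\}$. A triple $(M,g,\mathcal E)$ is an ALE manifold with group $\Gamma$ if
\begin{itemize}
\item $(M,g)$ is a complete connected Riemannian $n$-manifold without boundary;
\item $\mathcal E$ is an end of $M$ diffeomorphic to $(\mathbf R^n-B)/\Gamma$, on which $g-g_{euc}=O_2(\rho^{-\mu})$ for some $\mu>\frac{n-2}{2}$;
\item the scalar curvature $R(g)$ is integrable on $\mathcal E$.
\end{itemize}
Its mass is
$$
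m(M,g,\mathcal E)=\frac{1}{2(n-1)|\mathbf S^{n-1}|}\lim_{\rho\to\infty}\int_{S_\rho/\Gamma}(\partial_ig_{ij}-\partial_jg_{ii})\nu^j\,\mathrm d\sigma .
$$
\end{definition}

For trivial $\Gamma$, the positive mass theorem states that $R(g)\geq0$ implies $m\geq0$. It was proved by Schoen and Yau \cite{SY79} in low dimensions and by Witten \cite{Witten} for spin manifolds; see \cite{SY17,BHHSZ,BW,BZ} for higher dimensions. The generalized positive action conjecture of Hawking and Pope \cite{HP} predicted the same for ALE $4$-manifolds, and LeBrun \cite{LeBrun} disproved it. Counterexamples exist in every even dimension $n=2m\geq4$. The bundle $\mathcal O(-k)$ over $\mathbf{CP}^{m-1}$ carries a scalar-flat K\"ahler ALE metric with group $\mathbf Z_k$, and its mass has the sign of $m-k$ (see \cite{AR,HL}).

The known positive results for non-trivial $\Gamma$ therefore carry a further hypothesis. Dahl \cite{Dahl} needs a spin structure which matches the end, Hein and LeBrun \cite{HL} need a K\"ahler metric, and Alaee, Khuri and Kunduri \cite{AKK} need a torus symmetry. Zhu \cite{Zhu} assumes that the end is \emph{incompressible}, that is, $\pi_1(\mathcal E)\to\pi_1(M)$ is injective. The same condition underlies the positive mass theorems of Chen, Liu, Shi and Zhu \cite{CLSZ} for ALF and ALG manifolds. The latter authors observed that the Eguchi--Hanson metric has zero mass and a compressible end, and they suggested that a positive mass theorem might hold for the end $\mathbf R^4/\mathbf Z_2$ with no further condition.

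To our knowledge, no such unconditional theorem was known for any non-trivial group which occurs with a compressible end. Our main result shows that it holds whenever the group is small compared with the dimension.

\begin{theorem}\label{Thm: main}
For every integer $k\geq2$ there is an integer $n_0(k)$ with the following property. If $(M,g,\mathcal E)$ is an ALE manifold of dimension $n\geq n_0(k)$ with group $\Gamma$, where $2\leq|\Gamma|\leq k$, and if $R(g)\geq0$, then
$$
m(M,g,\mathcal E)>0 .
$$
\end{theorem}

\begin{remark}
The manifold may be simply connected and non-spin, and its other ends only have to be complete. The threshold must depend on $k$, since the metrics on $\mathcal O(-k)$ show that $n_0(k)>2k$. Our value of $n_0(k)$ is far larger, and we do not try to optimize it. In particular, the four-dimensional question of \cite{CLSZ} is not settled here.
\end{remark}

\subsection{Fill-ins of spherical space forms}
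For a closed Riemannian manifold $\Sigma$, Mantoulidis and Miao \cite{MM} defined $\Lambda(\Sigma)$ as the supremum of $\int_{\partial\Omega}H$ over all compact manifolds $\Omega$ with nonnegative scalar curvature, positive mean curvature $H$, and boundary isometric to $\Sigma$. This invariant is the reference term in their generalized Brown--York mass. Its value for round spheres comes from the theorem of Shi and Tam \cite{ST}, and its value for product $2$-tori was found in \cite{CLSZ}. Recent work \cite{Baer,FHH} gives general upper bounds for the total mean curvature. Theorem \ref{Thm: main} gives a sharp one for space forms.

\begin{proposition}\label{Prop: fill-in}
Let $2\leq|\Gamma|\leq k$ and $n\geq n_0(k)$, and give $\mathbf S^{n-1}/\Gamma$ the metric of curvature one. Then
$$
\Lambda(\mathbf S^{n-1}/\Gamma)\leq(n-1)\vol(\mathbf S^{n-1}/\Gamma).
$$
Equality holds if there is a one-ended ALE manifold with group $\Gamma$ and nonnegative scalar curvature. In particular, it holds for $\mathbf{RP}^{n-1}$ when $n\geq n_0(2)$ is even.
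\end{proposition}

\subsection{The idea of the proof}
If the end is incompressible, one passes to a covering with a Euclidean end. In general this covering exists only near infinity. We enlarge the metric, without losing scalar curvature, so that the covering extends across a wide band. This is done with polynomially many functions, modelled on $\Gamma$-invariant harmonic polynomials, by stretching the metric only where one of their gradients is at least of order $K=n^{3/4}$.

The rest of the manifold can then be shielded off at a cost of order $K^2/\rho^2$. The cost arises only where the geometry departs from the flat cone. A second stretching, along minimal graphs on the covering, gains curvature which controls the gradient of this departure. Hardy's inequality in dimension $n$ has a constant of order $n^2/\rho^2$, so for large $n$ the gain exceeds the cost.

Several ingredients are not ours. Lemma \ref{Lem: graph} is a weighted form of the Schoen--Yau identity \cite{SY81}. Repeated stretching along graphs with a weighted scalar curvature, including a modification of the graph equation at small slopes, appears in OpenAI's preprint \cite{OAI}. Wang and Zhang \cite{WZ} used asymptotically linear minimal graphs to obtain Hessian estimates from the mass. Shielding goes back to \cite{Gromov,LUY}, and the compactification of the end to Lohkamp \cite{Lohkamp}. The only scalar curvature obstruction we use is the width inequality of Bi and Zhu \cite{BZ}. The new ingredients are the threshold stretching of Lemma \ref{Lem: threshold}, the covering which it produces, and the estimate in Section \ref{Sec: estimate}.

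\subsection{The arrangement of this paper}
Section 2 contains the stretching formulas. Section 3 introduces shielded spaces and treats the trivial group. We prove Theorem \ref{Thm: main} in Section 4 and Proposition \ref{Prop: fill-in} in Section 5. The appendix solves the quasilinear equations used along the way.

\section{Weighted scalar curvature and stretching}

\subsection{Weights and corrections}
A \emph{weight} on $(M,g)$ is an operator on vector fields of the form
$$
\delta X=\Div_gX+V(X),
$$
where $V$ is a smooth $1$-form, not necessarily closed. Two weights differ by a $1$-form. The set of weights does not depend on $g$, so we may change $g$ and keep $\delta$. Define
$$
S=S(g,\delta)=R(g)-2\Div_gV-|V|^2 .
$$
For compactly supported $\varphi$, integration by parts gives
\begin{equation}\label{Eq: form}
\int 4|d\varphi|^2+R(g)\varphi^2=\int S\varphi^2+|2d\varphi-\varphi V|^2 .
\end{equation}
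Replacing $\delta$ by $\delta-X^\flat$ is called \emph{correcting by} $X$. It has the effect
\begin{equation}\label{Eq: correction}
S\longmapsto S+2\delta X-|X|^2 .
\end{equation}

\begin{lemma}\label{Lem: spreading}
Let $U$ be a compact connected domain and $B$ a closed ball in its interior. There is a smooth vector field $\Xi$ supported in $U$ such that $\delta\Xi>|\Xi|^2$ on $\operatorname{int}U-B$. One field works for all $(g,\delta)$ which are $C^0$-close to a given pair.
\end{lemma}
\begin{proof}
Take $f>0$ in $\operatorname{int}U$, with $f=0$ on $\partial U$ and with all critical points in $\operatorname{int}B$. Let $\zeta$ be its gradient for the given metric, and put $\Xi=e^{-a/f}\zeta$. Then $\delta\Xi=e^{-a/f}(af^{-2}\zeta(f)+\delta\zeta)$, and it suffices to take $a$ large.
\end{proof}

Suppose $S\geq c$ on $B$, where $c>0$ is small. Correcting by a small multiple of $c\,\Xi$ keeps $S\geq c/2$ on $B$. It does not decrease $S$ outside $B$, and it increases $S$ by a definite multiple of $c$ on any given compact subset of $\operatorname{int}U-B$. We call this \emph{spreading}.

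\subsection{Two ways to stretch a metric}
Let $z$ be a smooth function. Where $dz\neq0$, put $\nu=\nabla z/|dz|$, $H=\delta\nu$ and $\ell=\log|dz|$. Let $\II$ be the second fundamental form of the level sets $\Sigma$, and $\nabla^T$ the gradient along them. Restricting $\delta$ to tangent vector fields gives a weight on $\Sigma$, with weighted scalar curvature $S_\Sigma$. We claim that
\begin{equation}\label{Eq: foliation}
S=S_\Sigma-|\nabla^T\ell|^2-|\II|^2-H^2-2\nu(H).
\end{equation}
Indeed, with $H_0=\Div\nu$, the Gauss equation and the evolution of $H_0$ give
$$
R(g)=R_\Sigma-|\II|^2-H_0^2-2\nu(H_0)+2\Delta_\Sigma\ell-2|\nabla^T\ell|^2 .
$$
Moreover $H=H_0+V(\nu)$, the $1$-form of the weight on $\Sigma$ is $V^T-\nabla^T\ell$, and
$$
\Div V=\Div_\Sigma V^T-V(\nabla^T\ell)+\nu(V(\nu))+H_0V(\nu).
$$
Substitution gives \eqref{Eq: foliation}.

Now let $g'=g+(\lambda^{-2}-1)\nu^\flat\otimes\nu^\flat$ with $0<\lambda\leq1$, and let $\delta'-\delta$ be a multiple of $dz$. The new unit normal is $\lambda\nu$, and $S_\Sigma$ is unchanged. With $H'=\delta'(\lambda\nu)$ and $S'=S(g',\delta')$ we obtain
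\begin{equation}\label{Eq: difference}
\begin{split}
S'-S={}&|\nabla^T\ell|^2-|\nabla^T(\ell+\log\lambda)|^2+(1-\lambda^2)|\II|^2\\
&+H^2-H'^2+2\nu(H)-2\lambda\nu(H').
\end{split}
\end{equation}

\begin{lemma}\label{Lem: graph}
Let $W=\sqrt{1+|dz|^2}$, $Y=\nabla z/W$ and $f=\delta Y$. Then
$$
S(g+dz^2,\delta)\geq S(g,\delta)+f^2+2Y(f)+\frac{|\nabla^2z|^2}{2W^4}.
$$
\end{lemma}
\begin{proof}
By continuity we may assume $dz\neq0$. Write $|dz|=\tan\theta$, so that $\lambda=\cos\theta$. Then
$$
f=H\sin\theta+\nu(\theta)\cos\theta,\qquad H'=H\cos\theta-\nu(\theta)\sin\theta .
$$
It follows that $f^2+H'^2=H^2+\nu(\theta)^2$ and $\nu(H)=Y(f)+\lambda\nu(H')+\nu(\theta)^2$. Since $d\theta=\sin\theta\cos\theta\,d\ell$, formula \eqref{Eq: difference} becomes
$$
S'-S=f^2+2Y(f)+\sin^2\theta\left(|\II|^2+(1+\lambda^2)|\nabla^T\ell|^2+\lambda^2\nu(\ell)^2\right).
$$
Compare this with $|\nabla^2z|^2=\tan^2\theta\,(|\II|^2+2|\nabla^T\ell|^2+\nu(\ell)^2)$.
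\end{proof}

The second construction leaves the metric alone where the slope is below a threshold. Fix a smooth concave function $F$ with $F'>0$ and
$$
F(p)=p\quad(p\leq1),\qquad F(p)=\frac{2p}{\sqrt{1+p^2}}\quad(p\geq3).
$$
Fix a smooth nondecreasing function $\kappa(p)$ which equals $0$ for $p\leq3$ and $1$ for $p\geq6$, and put $\vartheta(p)=\int_0^p\kappa(t)t^{-1}\,dt$. Given $K>0$, set
$$
p=|dz|/K,\qquad \mathbf F(dz)=KF(p)\,\nu .
$$
Thus $\mathbf F(dz)=\nabla z$ where $p\leq1$.

\begin{lemma}\label{Lem: threshold}
Suppose $\delta\mathbf F(dz)=0$ on $\{p>1\}$. Then there is a smooth pair $(g',\delta')$, equal to $(g,\delta)$ on $\{p\leq3\}$, such that
$$
g\leq g'\leq e^{2\vartheta}g,\qquad |dz|_{g'}\leq6K,\qquad|\delta'-\delta|\leq\kappa|d\ell|,\qquad S'\geq S+\frac{\kappa|d\ell|^2}{1+p^2}.
$$
\end{lemma}
\begin{proof}
Take $\lambda=e^{-\vartheta}$, so that $d\log\lambda=-\kappa\,d\ell$. The function $\lambda p$ is nondecreasing in $p$ and constant for $p\geq6$. Hence $\lambda p\leq6$ everywhere, and $\lambda p\geq3$ on $\{p\geq3\}$. We work on the latter set. There the equation reads $H=-\phi\,\nu(\ell)$ with $\phi=(1+p^2)^{-1}$. We have
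\begin{equation}\label{Eq: kappa}
0\leq\phi(\lambda^{-2}-1)\leq\frac{1-\lambda^2}{9}\leq\kappa,
\end{equation}
because $1-\lambda^2\leq2\vartheta\leq2\kappa\log2$ for $p\leq6$.

Choose $\delta'$ so that $H'=H/\lambda$, namely
$$
\delta'-\delta=\left(\kappa-\phi(\lambda^{-2}-1)\right)\nu(\ell)\,\nu^\flat .
$$
The first line of \eqref{Eq: difference} is at least $\kappa(2-\kappa)|\nabla^T\ell|^2$. The second line equals
$$
H^2(1-\lambda^{-2})+2H\nu(\log\lambda)=\phi\left(2\kappa-\phi(\lambda^{-2}-1)\right)\nu(\ell)^2\geq\phi\kappa\,\nu(\ell)^2 .
$$
Together with \eqref{Eq: kappa}, this gives all the assertions.
\end{proof}

\section{Shielded spaces}

Let $h\colon M\to[0,\infty]$ be continuous, and locally Lipschitz where it is finite. On $\{h<\infty\}$ put
$$
P=S+h^2-2|dh| .
$$
Inequalities for $P$ are understood almost everywhere on this set. We say that $P$ is \emph{somewhere positive} if it has a positive lower bound on a non-empty open subset of it. Corrections and spreading act on $P$ as they do on $S$.

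\begin{definition}
A \emph{shielded space} with group $\Gamma$ is a quadruple $(M,g,\delta,h)$ such that
\begin{itemize}
\item $M$ is a connected manifold, possibly with boundary, which is the union of a compact set and an end $(\mathbf R^n-B)/\Gamma$;
\item on the end we have
\begin{equation}\label{Eq: decay}
g-g_{euc}=O_\infty(\rho^{3/2-n}),\qquad V=O_\infty(\rho^{1/2-n});
\end{equation}
\item $h=0$ near infinity and $h=\infty$ near $\partial M$.
\end{itemize}
\end{definition}

Changing $\delta$ in the interior of $\{h=\infty\}$ does not affect $P$. So we can always make the boundary \emph{mean convex}, meaning that $\delta\nu>0$ for the outer unit normal $\nu$ of its distance foliation.

We first give a version of Lohkamp's reduction. It applies to any connected manifold with an ALE end on which $h$ eventually vanishes.

\begin{lemma}\label{Lem: flatten}
Let $n\geq5$ and $P\geq0$. Suppose that $g-g_{euc}=O_2(\rho^{-\mu})$ and $V=O_1(\rho^{-\mu-1})$ with $\frac{n-2}2<\mu\leq n-2$, and that the limit
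$$
\mathfrak m=\lim_{\rho\to\infty}\int_{S_\rho/\Gamma}(\partial_ig_{ij}-\partial_jg_{ii}-2V_j)\nu^j\,\mathrm d\sigma
$$
exists. Assume either that $\mathfrak m<0$, or that $\mathfrak m=0$ and $P$ is somewhere positive. Then $(g,\delta)$ can be changed on the union of the end and a compact set so that $g=g_{euc}$ and $V=0$ near infinity, $P\geq0$, and $P$ is somewhere positive.
\end{lemma}
\begin{proof}
Suppose first that $\mathfrak m=0$. The field $X=-(\rho^{1-n}+\rho^{-n})\partial_\rho$ satisfies $\delta X=(1+o(1))\rho^{-n-1}$, so $\delta X\geq|X|^2$ far out. Spread so that $P$ has a positive lower bound on a far annulus. Then correct by a small multiple of $X$, cut off on that annulus. This keeps $P\geq0$ and makes $\mathfrak m<0$.

Now let $\mathfrak m<0$. For large $s$, interpolate between $(g,V)$ and $(g_{euc},0)$ on $\{2s\leq\rho\leq3s\}$. Up to an error $O(s^{-2\mu-2})=o(s^{-n})$, the new $S$ is the Euclidean divergence of the vector field in the definition of $\mathfrak m$. So its integral over this annulus is $-\mathfrak m+o(1)$, and $S\geq0$ on the rest of the end.

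Let $f$ be the product of $S$ and a cutoff which equals one on this annulus and is supported inside $A_s=\{s\leq\rho\leq4s\}$. Then $f=O(s^{-\mu-2})$ and $\int f\geq-\mathfrak m/2$. Let $b\geq0$ be a bump function at scale $s$ inside $A_s$ with $\int b=1$. Bogovskii's formula \cite[Section III.3]{Galdi} gives a smooth field $X$, supported in $A_s$, with
$$
2\Div_{euc}X=-f+b\int f,\qquad |X|=O(s^{-\mu-1}).
$$
After correcting by $X$ we have $S\geq b\int f-o(s^{-n})$ on $A_s$, and $b\int f\geq cs^{-n}$ on a ball of radius comparable to $s$. Rescaling by $s^{-1}$ and spreading on a larger annulus removes the error.
\end{proof}

We use the following form of Gromov's width inequality \cite{Gromov}, valid in all dimensions.

\begin{theorem}[Bi--Zhu]\label{Thm: BZ}
Let $X$ be a compact oriented Riemannian $n$-manifold with a smooth map $(X,\partial X)\to(T^{n-1}\times[-1,1],T^{n-1}\times\{\pm1\})$ of non-zero degree. If $R+2\Delta f-|df|^2\geq\sigma>0$ for some smooth function $f$, then the distance between the preimages of the two boundary tori is at most $2\pi\sqrt{2/\sigma}$.
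\end{theorem}

This is \cite[Theorem B]{BZ} with $Y=T^{n-1}$, $k=1$ and $\lambda=\min\{0,\Lambda_n\}\geq-1$, in the notation used there. For $\lambda\leq0$ the weighted scalar curvature of that paper is at least the expression above.

\begin{proposition}\label{Prop: Euclidean}
Let $n\geq5$. There is no shielded space with trivial group such that $P\geq0$ and $P$ is somewhere positive.
\end{proposition}
\begin{proof}
Suppose there is one. By \eqref{Eq: decay} we have $\mathfrak m=0$, so Lemma \ref{Lem: flatten} makes the end Euclidean. Identify the opposite faces of a large cube. This gives a compact manifold $N$, made of a flat punctured torus and a \emph{core}. Passing to the orientation covering if necessary, and counting the second torus as part of the core, we may assume that $N$ is oriented.

Make $\partial N$ mean convex, and replace $h$ by its minimum with a large constant. Then $P\geq0$ on all of $N$, and $P\geq1$ near $\partial N$. After spreading and mollifying $h$, we may assume that $h$ is smooth, supported in the core and positive on $\partial N$, and that $P\geq c>0$.

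Cut $N$ along a flat $(n-1)$-torus and glue $2J$ copies in a row. The resulting manifold $N_J$ is bounded by two tori $T_\pm$ and the copies of $\partial N$. Choose a smooth function $h_1$ with $|dh_1|\leq c/4$ which is constant on each core, positive on the right half and negative on the left half. By taking $J$ large, we make $|h_1|$ as large as we wish near $T_\pm$. Put $\bar h=h_1+h$ on the right half and $\bar h=h_1-h$ on the left half. Change $\delta$ near $T_\pm$ to make these tori mean convex. The cost of this does not depend on $J$ and is absorbed by $h_1^2$. So
$$
S+\bar h^2-2|d\bar h|\geq c/2\quad\text{on }N_J,\qquad \bar h\neq0\quad\text{on }\partial N_J .
$$
Collapsing the cores gives a map $\pi\colon N_J\to T^{n-1}$ which has degree $\pm1$ on $\partial N_J\cap\{\bar h>0\}$.

For $t>0$, Lemma \ref{Lem: Dirichlet} gives a solution of
$$
\delta\Big(\frac{\nabla v}{\sqrt{1+|dv|^2}}\Big)=\bar h+tv\quad\text{in }N_J,\qquad v=-\bar h/t\quad\text{on }\partial N_J .
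$$
Fix $\epsilon>0$ with $\epsilon<\min_{\partial N_J}|\bar h|$ and $2\epsilon\max|\bar h|\leq c/4$. Since $Y(v)\geq0$, Lemma \ref{Lem: graph} gives $S(g+dv^2,\delta)\geq c/4$ on $\{|v|\leq\epsilon/t\}$.

Choose $\epsilon/(2t)<l<l'<\epsilon/t$ such that $\pm l$ and $\pm l'$ are regular values of $v$. By \eqref{Eq: form}, on each component of $\{|v|\leq l'\}$ the first Dirichlet eigenvalue of $-4\Delta+R$ for the metric $g+dv^2$ is at least $c/4$. If $\varphi>0$ is the eigenfunction, then $f=-2\log\varphi$ satisfies $R+2\Delta f-|df|^2\geq c/4$.

The level $\{v=-l\}$ is homologous to $\partial N_J\cap\{\bar h>0\}$. So $(\pi,v/l)$ has non-zero degree on some component of $\{|v|\leq l\}$. This band has width at least $2l>\epsilon/t$ in the metric $g+dv^2$. For small $t$ this contradicts Theorem \ref{Thm: BZ}.
\end{proof}

\section{Proof for Theorem \ref{Thm: main}}

In this section $C$ and $c$ denote positive constants which \emph{depend only on $k$}, and $n$ is large in terms of $k$. Constants hidden in $O(\cdot)$ at infinity may depend on $n$ and on the space. We put
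$$
K=n^{3/4},\qquad N=n^{1/8}.
$$
The main step is the following reduction to the trivial group.

\begin{proposition}\label{Prop: unfolding}
Let $n\geq n_0(k)$, and let $(M,g,\delta,h)$ be a shielded space with group $\Gamma$, where $2\leq|\Gamma|\leq k$. There is a radius $s$, depending only on $n$, $k$, the support of $h$ and the bounds in \eqref{Eq: decay}, with the following property. Put $A=\{s\leq\rho\leq2s\}$.

For every small $\varepsilon>0$ there are a shielded space $(X,\tilde g,\tilde\delta,\tilde h)$ with trivial group, a local diffeomorphism $X\to M$, and a smooth function $\cG\geq0$ on $X$ such that $\tilde h\geq h$ and
\begin{equation}\label{Eq: goal}
\tilde P\geq P+\tfrac12\cG-C\varepsilon^2\mathbf 1_A .
\end{equation}
Over $\{\rho\geq s/2\}$ the map is the quotient by $\Gamma$, and $\tilde h=0$. There $\tilde g$, $\tilde\delta$ and $\cG$ converge smoothly on compact sets along a sequence $\varepsilon\to0$. The limit of $\cG$ vanishes identically on $A$ only if $g$ is flat on $A$.
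\end{proposition}

Here and below, objects on $M$ are pulled back to $X$ without change of notation.

\subsection{The model map}
Every $\gamma\neq1$ in $\Gamma$ has eigenvalues which are roots of unity of order between $2$ and $k$. So it moves every unit vector by an angle of at least $2\pi/k$.

\begin{lemma}\label{Lem: model}
There are an integer $q_0=q_0(k)$, smooth $\Gamma$-invariant functions $z^0_0,\ldots,z^0_L$ on $\mathbf R^n-\{0\}$ which are homogeneous of degree one, and numbers $w_a>0$, such that $L\leq2(2n)^{q_0+1}$ and the following hold. Write $\Phi=(z^0_a)$ and $\|e\|^2=\sum_aw_ae_a^2$.
\begin{itemize}
\item[(i)] $z^0_0=\rho$, $w_0=1$ and $\sum_aw_a=3$.
\item[(ii)] $\Delta z^0_a=-c_az^0_a/\rho^2$ for constants $c_a$ with $|c_a|\leq Cn$.
\item[(iii)] $|\nabla^jz^0_a|\leq C\sqrt n\,\rho^{1-j}$ in operator norm for $j=0,1,2$, and $\|\Phi\|\leq C\rho$.
\item[(iv)] If $x,x'$ are unit vectors with $\|\Phi(x)-\Phi(x')\|<1$, then the angle between $x$ and some $\gamma x'$ is less than $\pi/(2k)$.
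\end{itemize}
\end{lemma}
\begin{proof}
Put $T_q(x)=\sum_\gamma(\gamma x)^{\otimes q}$ and $T=(T_{q_0},T_{q_0+1})$. Then
$$
\langle T(x),T(x')\rangle=|\Gamma|\sum_\gamma\beta(x\cdot\gamma x'),\qquad\beta(t)=t^{q_0}(1+t).
$$
We have $\beta(1)=2$, and $\beta\to0$ uniformly on $[-1,\cos\frac\pi{2k}]$ as $q_0\to\infty$. So we can fix $q_0=q_0(k)$ such that $|T(x)-T(x')|^2\geq3$ for unit vectors whose orbits are at angle at least $\pi/(2k)$.

Let $q\in\{q_0,q_0+1\}$. The harmonic part of $T_q$ is $T_q^\circ=\sum_{j\geq0}b_j\rho^{2j}\Delta^jT_q$, where $b_0=1$ and $|b_j|\leq Cn^{-j}$. The tensor $\Delta^jT_q$ is a sum of at most $C$ permutations of tensors $I^{\otimes j}\otimes(\gamma x)^{\otimes(q-2j)}$, where $I=\sum_ie_i\otimes e_i$. Since $|I|=\sqrt n$, we have $|T_q^\circ-T_q|\leq Cn^{-1/2}$ on the unit sphere.

There is a $q$-linear form $\mathsf L$ on $\mathbf R^n$ with all coefficients $\pm1$ and norm at most $C\sqrt n$. Indeed, for random signs its value on a $q$-tuple of unit vectors exceeds $t$ in modulus with probability at most $2e^{-t^2/2}$, and it suffices to test tuples from a $\frac1{2q}$-net with at most $(5q)^n$ points.

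Take a Hadamard matrix of order $n'\in[n,2n)$ and keep $n$ of its columns. Each row defines a diagonal sign matrix. Composing the $q$ arguments of $\mathsf L$ with these matrices gives $n'^q$ forms $\mathsf L_a$ of the same norm. By orthogonality of the columns, the average of $\mathsf L_a(\mathsf T)^2$ equals $|\mathsf T|^2$ for every tensor $\mathsf T$.

For both values of $q$ we take $z^0_a=\rho^{1-q}\mathsf L_a(T_q^\circ)$ and $w_a=n'^{-q}$. Then (ii) holds with $c_a=q(q+n-2)-(n-1)$, and with $c_0=-(n-1)$. Inserting $I^{\otimes j}$ into $\mathsf L_a$ increases its norm by a factor of at most $n^j$, and this is compensated by $b_j$. This gives (iii). Property (iv) follows from the choice of $q_0$.
\end{proof}

\subsection{The first stretching and the covering}
We construct functions $z_0,\ldots,z_L$ on $M$ one after another, starting from $(g_0,\delta_0)=(g,\delta)$. We write $r=z_0$. Fix a cutoff $\chi$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$.

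Let $f_0\geq0$ be a smooth function of $z_0$ which equals $(n-1)/z_0$ for $z_0\geq\varepsilon$ and vanishes for $z_0\leq\varepsilon/2$. For $a\geq1$ let
$$
f_a=-\frac{c_a}{r}\,\sigma\Big(\frac{z_a}{r}\Big).
$$
Here $\sigma$ is smooth and supported in $[-C\sqrt n,C\sqrt n]$, with $|\sigma'|\leq1$, and $\sigma(t)=t$ for $|t|\leq2\max_{a,\,|x|=1}|z_a^0(x)|+1$.

Given $(g_a,\delta_a)$, we make $\partial M$ mean convex and solve
\begin{equation}\label{Eq: z}
\delta_a\mathbf F_a(dz_a)=\chi(p_a)f_a,\qquad p_a=|dz_a|_{g_a}/K,
\end{equation}
where $\mathbf F_a$ is the flux of Section 2 for the metric $g_a$. By Lemma \ref{Lem: exterior} there is a smooth solution with
\begin{equation}\label{Eq: z decay}
z_a-z_a^0=O_\infty(\rho^{1-3n/4}),
\end{equation}
and $r\geq\varepsilon/2$ by the maximum principle. Lemma \ref{Lem: threshold} now gives $(g_{a+1},\delta_{a+1})$. Since $|dz_a^0|\leq C\sqrt n\ll K$, nothing changes near infinity.

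Let $(\hat g,\hat\delta)$ be the final pair. From now on, norms and gradients refer to $\hat g$ unless indicated otherwise. We have $\hat g\geq g$ and $|dz_a|\leq6K$ for all $a$. On $\{h<\infty\}$,
\begin{equation}\label{Eq: gain 1}
S(\hat g,\hat\delta)\geq S+\cG_1,\qquad\cG_1=\sum_a\frac{\kappa(p_a)\,|d\log p_a|^2_{g_a}}{1+p_a^2}.
\end{equation}
We also put $\Theta=\sum_a\vartheta(p_a)$ and $z=(z_a)$.

For a small constant $\tau\in(0,\frac1{10})$ define
$$
D=\frac{1}{\tau r}\,\inf_{x\neq0}\|z-\Phi(x)\| .
$$
This function is locally Lipschitz and tends to zero at infinity. Moreover,
\begin{equation}\label{Eq: dD}
|dD|\leq CK/r\quad\text{on }\{D<2\}.
\end{equation}

For $y\in\{D<2\}$ consider the non-empty $\Gamma$-invariant set
$$
\mathcal A(y)=\{x\neq0:\|z(y)-\Phi(x)\|<2\tau r(y)\}.
$$
Its elements satisfy $||x|-r(y)|<2\tau r(y)$. So for $x,x'\in\mathcal A(y)$ we have $\|\Phi(x/|x|)-\Phi(x'/|x'|)\|\leq C\tau$. Fix $\tau=\tau(k)$ such that this is less than one.

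By Lemma \ref{Lem: model}(iv), making an angle less than $\pi/k$ is then an equivalence relation on $\mathcal A(y)$, and $\Gamma$ permutes its classes simply transitively. An element of $\mathcal A(y)$ also lies in $\mathcal A(y')$ for $y'$ near $y$. Hence the pairs consisting of a point $y$ and a class in $\mathcal A(y)$ form a $\Gamma$-covering of $\{D<2\}$. Near infinity the lifts of $y$ to $\mathbf R^n$ belong to $\mathcal A(y)$, by \eqref{Eq: z decay}. So there the covering is the quotient map $\mathbf R^n-B\to(\mathbf R^n-B)/\Gamma$.

Choose a closed domain with smooth compact boundary in $\{D<2\}\cap\operatorname{int}M$ whose interior contains the closure of
$$
\Omega=\{D<1\}\cap\{h<\infty\}.
$$
Let $X$ be the component of its preimage which contains the Euclidean end. The new shielding function will be finite exactly on $\Omega$. So we may change the weight near $\partial X$ whenever we need mean convexity.

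\subsection{The second stretching}
On $X$ put $g^{(0)}=\hat g$. For $i=1,\ldots,n$ we successively solve
\begin{equation}\label{Eq: u}
\hat\delta Y_i=0,\qquad Y_i=\frac{\nabla^{(i-1)}u_i}{W_i},\qquad W_i^2=1+|du_i|^2_{g^{(i-1)}},
\end{equation}
and set $g^{(i)}=g^{(i-1)}+du_i^2$. By Lemma \ref{Lem: exterior} we can take
\begin{equation}\label{Eq: u decay}
u_i-x_i=O_\infty(\rho^{5/2-n}).
\end{equation}
Let $\tilde g=g^{(n)}$. After a dilation of the coordinates, $(\tilde g,\hat\delta)$ satisfies \eqref{Eq: decay}. By Lemma \ref{Lem: graph} and \eqref{Eq: gain 1}, on $\Omega$ we have
\begin{equation}\label{Eq: gain}
S(\tilde g,\hat\delta)\geq S+\cG,\qquad\cG=\cG_1+\sum_i\frac{|\nabla^{(i-1)}du_i|^2_{g^{(i-1)}}}{2W_i^4}.
\end{equation}

Put $u=(u_1,\ldots,u_n)$, $G=(\langle du_i,du_j\rangle)$ and $e=z-\Phi(u)$, where $\Phi(0)=0$. Let $\psi$ be a cutoff which equals $1$ outside $\{\rho>s\}$ and $0$ on $\{\rho\geq2s\}$, with $|d\psi|\leq1$. We measure the departure from the flat cone by
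$$
\omega^2=|G-I|^2+\Theta^2+\frac{\|e\|^2}{r^2}+\frac{\varepsilon^2\psi^2}{r^2},
$$
where matrices carry the Hilbert--Schmidt norm. Note that $D\leq\omega/\tau$.

The bounds in \eqref{Eq: z decay} and \eqref{Eq: u decay} do not depend on $\varepsilon$. So we can fix $s$ such that, for all small $\varepsilon$, on $\{\rho\geq s/2\}$ we have
$$
h=0,\qquad(\hat g,\hat\delta)=(g,\delta),\qquad r\geq1,\qquad\omega<\tau/8 .
$$

Let $\mathcal U=\Omega\cap\{\omega<\tau/2\}$. On $\mathcal U$ we have $r>\varepsilon$ and $0.9\,r\leq|u|\leq1.1\,r$. Write $\bar Y_i=\sqrt2\,Y_i$ and $|de|^2=\sum_aw_a|de_a|^2$.

\begin{lemma}\label{Lem: pointwise}
The following estimates hold on $\mathcal U$.
\begin{itemize}
\item[(i)] $\tilde g\leq3\hat g$ and $|dG|^2\leq C\cG$. The matrix $(du_j(\bar Y_i))$ differs from $I$ by at most $C\omega$, and $|\sum_it_i(\bar Y_i-\nabla u_i)|\leq C\omega|t|$ for all $t\in\mathbf R^n$.
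\item[(ii)] $e^{-2\Theta}\hat g\leq g_a\leq\hat g$ and $|d\Theta|^2+|\hat\delta-\delta_a|^2\leq CN\cG$ for all $a$.
\item[(iii)] $|de|\leq CK$ and
$$
|d\omega|^2\leq C\Big(N\cG+\frac{|de|^2}{r^2}+\frac{K^2\omega^2}{r^2}+\varepsilon^2\mathbf 1_A\Big).
$$
\end{itemize}
\end{lemma}
\begin{proof}
(i) Since $|G-I|\leq\frac12$, all the metrics $g^{(i)}$ lie between $\hat g$ and $3\hat g$. Let $U$ be the upper triangular matrix with $U_{ii}=W_i$ and $U_{ij}=du_j(Y_i)$ for $i<j$. The inverse metric and the connection of a graph are given by
$$
(g^{(i)})^{-1}=(g^{(i-1)})^{-1}-Y_i\otimes Y_i,\qquad\nabla^{(i)}\alpha=\nabla^{(i-1)}\alpha-\frac{\alpha(Y_i)}{W_i}\nabla^{(i-1)}du_i
$$
for $1$-forms $\alpha$. It follows that
$$
\nabla u_j=\sum_iU_{ij}Y_i,\qquad U^TU=I+G,\qquad\nabla du_j=\sum_iU_{ij}\frac{\nabla^{(i-1)}du_i}{W_i}.
$$
The operator norm of $U$ is at most $2$. Hence $\sum_j|\nabla du_j|^2\leq C\cG$, and so $|dG|^2\leq C\cG$.

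Write $U=\sqrt2(I+Q)$ with $Q$ upper triangular. Then $Q+Q^T+Q^TQ=\frac12(G-I)$, which gives $\sqrt2|Q|-|Q|^2\leq\frac12|G-I|$. The Cholesky factor depends continuously on $G$. Moving along the segment from $I$ to $G$, we conclude that $|Q|\leq|G-I|\leq\omega$. The remaining claims follow from $\nabla u_j=\bar Y_j+\sum_iQ_{ij}\bar Y_i$.

(ii) The comparison of metrics comes from Lemma \ref{Lem: threshold}. Since $\Theta\leq1$, all $p_a$ are at most $18$. Put $j=8(q_0+1)$. As a function of $\log p$, $\vartheta$ is nondecreasing and has derivative $\kappa$, and its $j$-th derivative is bounded. So the Landau--Kolmogorov inequality on a half-line gives $\kappa\leq C\vartheta^{1-1/j}$. By H\"older's inequality,
$$
\sum_a\kappa(p_a)\leq C(L+1)^{1/j}\Theta^{1-1/j}\leq CN .
$$
Both $|d\Theta|$ and $|\hat\delta-\delta_a|$ are at most $\sum_b\kappa(p_b)|d\log p_b|_{g_b}$. By the Cauchy--Schwarz inequality this is at most $C(N\cG_1)^{1/2}$.

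(iii) We have $|dz_a|\leq6K$ and $|d(z_a^0(u))|\leq C\sqrt n$, which bounds $|de|$. The last estimate follows by differentiating $G-I$, $\Theta$, $e/r$ and $\varepsilon\psi/r$, and using $|dr|\leq6K$.
\end{proof}

\subsection{The main estimate}\label{Sec: estimate}
The next lemma is a Hardy inequality for $\omega$, written as a pointwise inequality for a divergence.

\begin{lemma}\label{Lem: Hardy}
There is a smooth vector field $Z$ on $\{\omega<\tau/2\}$ such that on $\mathcal U$
$$
|Z|\leq\frac{Cn\omega}{r},\qquad\hat\delta Z\geq\frac{n^2\omega^2}{4r^2}-C\left(N\cG+\varepsilon^2\mathbf 1_A\right).
$$
Near infinity, $Z=O_\infty(\rho^{-1-3n/2})$.
\end{lemma}
\begin{proof}
{\it Step 1. We compare $z$ with $\Phi(u)$.} Put
$$
E_a=\mathbf F_a(dz_a)-\sum_i\partial_iz_a^0(u)\,\bar Y_i .
$$
The covector $d(z_a^0(u))$ has length at most $C\sqrt n$, so $\mathbf F_a$ maps it to its $g_a$-dual. By Lemma \ref{Lem: pointwise}, this dual differs from the sum above by at most $C\sqrt n\,\omega$. On covectors of length at most $18K$, the derivative of $\mathbf F_a$ has eigenvalues in $[c,1]$. Therefore
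\begin{equation}\label{Eq: E}
|E_a|\leq C|de_a|+C\sqrt n\,\omega,\qquad de_a(E_a)\geq c|de_a|^2-Cn\omega^2 .
\end{equation}

By \eqref{Eq: z} and \eqref{Eq: u},
$$
\hat\delta E_a=(\hat\delta-\delta_a)\mathbf F_a(dz_a)+\chi(p_a)f_a-\sum_{i,j}\partial_i\partial_jz_a^0(u)\,du_j(\bar Y_i).
$$
We estimate the three terms.
\begin{itemize}
\item The first is at most $CK(N\cG)^{1/2}$, by Lemma \ref{Lem: pointwise}(ii).
\item The Hessian of $z_a^0$ has Hilbert--Schmidt norm at most $Cn/r$ at $u$. So the sum differs from $(\Delta z_a^0)(u)$ by at most $Cn\omega/r$.
\item If $p_a\geq\frac12$, then $|de_a|\geq cK$. Since $|f_a|\leq Cn^{3/2}/r$ and $n^{3/2}=K^2$, we get $|(1-\chi(p_a))f_a|\leq CK|de_a|/r$. Also, by Lemma \ref{Lem: model}(ii) and the definition of $f_a$,
$$
|f_a-(\Delta z_a^0)(u)|\leq Cn\left(|e_a|+\sqrt n\,|e_0|\right)/r^2 .
$$
\end{itemize}
As $|e_0|\leq\omega r$, we obtain
\begin{equation}\label{Eq: div E}
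|\hat\delta E_a|\leq C\Big(K(N\cG)^{1/2}+\frac{K|de_a|}{r}+\frac{n|e_a|}{r^2}+\frac{K^2\omega}{r}\Big).
\end{equation}

Now let $Z_1=r^{-2}\sum_aw_ae_aE_a$. Then $|Z_1|\leq CK\omega/r$ and
$$
\hat\delta Z_1=\frac1{r^2}\sum_aw_a\Big(de_a(E_a)+e_a\hat\delta E_a-\frac{2e_a}{r}\,dr(E_a)\Big).
$$
Insert \eqref{Eq: E} and \eqref{Eq: div E}, and use $\|e\|\leq\omega r$, $|dr|\leq6K$ and $\sum_aw_a=3$. This gives
\begin{equation}\label{Eq: Z1}
\begin{split}
\hat\delta Z_1&\geq\frac{c|de|^2}{r^2}-\frac{CK\omega}{r}\Big(\frac{|de|}{r}+(N\cG)^{1/2}\Big)-\frac{CK^2\omega^2}{r^2}\\
&\geq\frac{c|de|^2}{2r^2}-\frac{CK^2\omega^2}{r^2}-CN\cG .
\end{split}
\end{equation}

{\it Step 2. We add the radial field.} Let $Z_2=|u|^{-2}\sum_iu_i\bar Y_i$. By Lemma \ref{Lem: pointwise}(i) we have $|Z_2|\leq C/r$ and
$$
\hat\delta Z_2=\frac{\sum_idu_i(\bar Y_i)}{|u|^2}-\frac{2\sum_{i,j}u_iu_j\,du_j(\bar Y_i)}{|u|^4}\geq\frac{n-C\sqrt n}{|u|^2}\geq\frac{n}{2r^2}.
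$$
Hence
$$
\hat\delta(n\omega^2Z_2)\geq\frac{n^2\omega^2}{2r^2}-\frac{Cn\omega|d\omega|}{r}\geq\frac{n^2\omega^2}{3r^2}-C|d\omega|^2 .
$$
Take $Z=C_1Z_1+n\omega^2Z_2$. Choose $C_1=C_1(k)$ so large that the first term of \eqref{Eq: Z1} absorbs the term $|de|^2/r^2$ coming from Lemma \ref{Lem: pointwise}(iii). The terms $CK^2\omega^2/r^2$ are absorbed because $K^2=n^{3/2}\ll n^2$. The decay of $Z$ follows from \eqref{Eq: z decay} and \eqref{Eq: u decay}.
\end{proof}

\begin{proof}[Proof for Proposition \ref{Prop: unfolding}]
Let $\eta$ and $\xi$ be smooth functions of $\omega$ with values in $[0,1]$ such that
$$
\eta=\begin{cases}0,&\omega\leq\tau/8,\\1,&\omega\geq\tau/4,\end{cases}\qquad\xi=\begin{cases}1,&\omega\leq\tau/4,\\0,&\omega\geq\tau/3.\end{cases}
$$
For a constant $C_2=C_2(k)\geq1$ to be fixed below, define
$$
h_*=\frac{C_2K\eta}{r(1-D)}\quad\text{on }\{D<1\},\qquad h_*=\infty\quad\text{on }\{D\geq1\}.
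$$
Since $\omega\geq\tau D$, we have $\eta=1$ near $\{D=1\}$, so $h_*$ is continuous. Put $\tilde h=h+h_*$, and let $\tilde\delta$ be the correction of $\hat\delta$, with respect to $\tilde g$, by
$$
\Xi=n^{-1/4}\xi^2Z .
$$
Then $(X,\tilde g,\tilde\delta,\tilde h)$ is a shielded space with trivial group. Since $\tilde g\geq\hat g\geq g$ and $h,h_*\geq0$, formulas \eqref{Eq: correction} and \eqref{Eq: gain} give
\begin{equation}\label{Eq: total}
\tilde P\geq P+\cG+\left(2\hat\delta\Xi-|\Xi|^2_{\tilde g}\right)+\left(h_*^2-2|dh_*|\right)\quad\text{on }\Omega .
\end{equation}

By Lemma \ref{Lem: Hardy},
$$
4\xi|d\xi||Z|\leq\frac{\xi^2n^2\omega^2}{8r^2}+C|d\xi|^2,\qquad|\Xi|^2_{\tilde g}\leq\frac{Cn^{3/2}\xi^2\omega^2}{r^2}.
$$
By Lemma \ref{Lem: pointwise}(iii), on $\mathcal U$ we have
\begin{equation}\label{Eq: crude}
|d\omega|^2\leq C\left(N\cG+K^2r^{-2}+\varepsilon^2\mathbf 1_A\right).
\end{equation}
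Since $n^{-1/4}N\to0$, for large $n$ we obtain
\begin{equation}\label{Eq: Xi}
2\hat\delta\Xi-|\Xi|^2_{\tilde g}\geq\frac{n^{7/4}\xi^2\omega^2}{4r^2}-\frac{\cG}{4}-C\varepsilon^2\mathbf 1_A-\frac{K^2}{4r^2}\mathbf 1_{\{\omega\geq\tau/4\}} .
\end{equation}
It remains to estimate the last bracket of \eqref{Eq: total}. There are three regions.

{\it Case 1. $\omega\leq\tau/8$.} Here $h_*=0$, and there is nothing to prove.

{\it Case 2. $\omega\geq\tau/4$.} Here $\eta=1$. By \eqref{Eq: dD} and $|dr|\leq6K$, we have $|dh_*|\leq CC_2^{-1}h_*^2$ with $C$ independent of $C_2$. Fix $C_2$ so that
$$
h_*^2-2|dh_*|\geq\frac{h_*^2}{2}\geq\frac{K^2}{2r^2}.
$$
This absorbs the last term of \eqref{Eq: Xi}.

{\it Case 3. $\tau/8<\omega<\tau/4$.} Here $D\leq\frac14$ and $\xi=1$. By \eqref{Eq: dD} and \eqref{Eq: crude},
$$
2|dh_*|\leq\frac{CK^2}{r^2}+\frac{CK}{r}|d\omega|\leq\frac{\cG}{4}+\frac{CNK^2}{r^2}+\varepsilon^2\mathbf 1_A .
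$$
Since $NK^2=n^{13/8}\ll n^{7/4}$ and $\omega>\tau/8$, the first term of \eqref{Eq: Xi} absorbs the middle term.

This proves \eqref{Eq: goal}. On $\{\rho\geq s/2\}$ the functions $z_a$ and $u_i$ are locally bounded in $C^\infty$ independently of $\varepsilon$, which gives the asserted convergence. If the limit of $\cG$ vanishes on $A$, then Lemma \ref{Lem: pointwise}(i) and its proof show that the limits of $du_1,\ldots,du_n$ form a parallel coframe for $g$ there. So $g$ is flat on $A$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof for Theorem \ref{Thm: main}]
Suppose that $m(M,g,\mathcal E)\leq0$. We start with $V=0$ and $h=0$, and we may assume $\mu\leq n-2$.

{\it Case 1. The mass is negative, or $g$ is not Ricci flat.} We first arrange the hypotheses of Lemma \ref{Lem: flatten}. They already hold unless $m=0$ and $R(g)\equiv0$. In that case take a cutoff $\varphi\geq0$, supported in a small ball, with $\varphi\Ric\not\equiv0$, and let $g_t=g-t\varphi\Ric$. Then $R(g_t)=O(t)$ is supported in the ball, and
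$$
\int R(g_t)\,\mathrm d\mu_{g_t}=t\int\varphi|\Ric|^2\,\mathrm d\mu_g+O(t^2).
$$
As in the proof of Lemma \ref{Lem: flatten}, a compactly supported correction of size $O(t)$ gives $S\geq ctb-O(t^2)$ on its support, where $b$ is a fixed bump function. For small $t>0$, spreading makes $S\geq0$ and somewhere positive.

By Lemma \ref{Lem: flatten} we now have a complete pair $(g,\delta)$ with $g=g_{euc}$ and $V=0$ near the infinity of $\mathcal E$, such that $S\geq0$ and $S$ is somewhere positive.

Next we shield the other ends. Let $d$ be the distance to a closed neighborhood of the infinity of $\mathcal E$ with compact boundary. By completeness $\{1\leq d\leq2\}$ is compact, so after spreading $S>0$ on it. Let $\zeta$ be a cutoff which equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Put $h=4\zeta(d)/(T-d)$ for $d<T$, and $h=\infty$ for $d\geq T$. Then $h^2-2|dh|$ is nonnegative for $d\geq2$, and it is at least $-O(T^{-1})$ for $d\leq2$. So $P\geq0$ for large $T$. Restricting to a suitable domain containing $\{d\leq T+1\}$, we get a shielded space with $P\geq0$ and $P$ somewhere positive.

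Let $A$ be the annulus of Proposition \ref{Prop: unfolding}, chosen for slightly larger bounds in \eqref{Eq: decay}. A small spreading preserves these bounds and gives $P\geq c'>0$ on $A$. For small $\varepsilon$, \eqref{Eq: goal} then shows that $\tilde P\geq0$ and that $\tilde P$ is somewhere positive. This contradicts Proposition \ref{Prop: Euclidean}.

{\it Case 2. The mass is zero and $g$ is Ricci flat.} By the splitting theorem \cite{CG}, $M$ has only one end. By \cite{BKN} there are coordinates in which $g-g_{euc}=O_\infty(\rho^{1-n})$. So $(M,g,\Div_g,0)$ is a shielded space with $P=0$.

A complete flat manifold with Euclidean volume growth is $\mathbf R^n$. Since $\Gamma$ is non-trivial, $g$ is not flat. As $g$ is analytic, it is not flat on $A$.

Apply Proposition \ref{Prop: unfolding} along its sequence $\varepsilon\to0$. We get $\tilde P\geq c'>0$ on a fixed ball in $A$, $\tilde P\geq-C\varepsilon^2$ on $A$, and $\tilde P\geq0$ elsewhere. The pairs $(\tilde g,\tilde\delta)$ converge on a slightly larger annulus. So one fixed spreading on that annulus makes $\tilde P\geq0$ and somewhere positive for all small $\varepsilon$ in the sequence. This again contradicts Proposition \ref{Prop: Euclidean}.
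\end{proof}

\section{Proof for Proposition \ref{Prop: fill-in}}

Let $\Omega$ be a fill-in of $\mathbf S^{n-1}/\Gamma$ with $R\geq0$ and $H>0$. By \cite[Theorem 2.1 and Lemma 4.2]{ST} there is a scalar-flat asymptotically flat metric $v^2d\rho^2+\rho^2g_{\mathbf S^{n-1}}$ on $\{\rho\geq1\}$ whose boundary has mean curvature $H$. Its mass is at most a positive multiple of $\int(n-1-H)$. The function $v$ is $\Gamma$-invariant by uniqueness, so we can glue the quotient to $\Omega$.

The smoothing and conformal correction of Miao \cite{Miao} apply without change to an ALE end. They produce smooth ALE metrics with nonnegative scalar curvature whose masses converge to the mass of the glued metric. Theorem \ref{Thm: main} therefore gives $\int(n-1-H)\geq0$, which is the desired inequality.

Now suppose there is a one-ended ALE manifold with group $\Gamma$ and $R\geq0$. By the density theorem \cite{SY81b} we may assume that its metric is $\varphi^{4/(n-2)}g_{euc}$ on $\{\rho\geq\rho_0\}$, where $\varphi$ is harmonic and tends to one. For large $a$, the function $\min\{\varphi,\frac12+a\rho^{2-n}\}$ equals $\varphi$ near $\{\rho=\rho_0\}$, is radial near infinity, and is superharmonic. Replace $\varphi$ by a superharmonic smoothing of it.

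Large coordinate spheres are now round, and they bound domains with $R\geq0$. After rescaling them to curvature one, their mean curvatures tend to $n-1$. So the upper bound equals the supremum. For $\mathbf{RP}^{n-1}$ with $n$ even, we start from the scalar-flat metric on $\mathcal O(-2)$. \qed

\appendix
\section{Analytic preparation}

In this appendix $\mathbf F$ denotes either the flux of Lemma \ref{Lem: threshold}, or the flux $\nabla z/\sqrt{1+|dz|^2}$ with $K=1$ and $F(p)=p/\sqrt{1+p^2}$. After dividing $z$ by $K$, the operator is
\begin{equation}\label{Eq: operator}
\delta\mathbf F(dz)=\frac{F(p)}{p}\left(\mathsf a^{ij}\nabla_i\nabla_jz+V(\nabla z)\right),\qquad\mathsf a=g^{-1}-\Big(1-\frac{pF'}{F}\Big)\nu\otimes\nu .
\end{equation}
Here $0<pF'/F\leq\min\{1,C/(1+p^2)\}$. For $p\geq3$ this is a constant multiple of the weighted minimal surface operator.

\begin{lemma}\label{Lem: Dirichlet}
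Let $(N,g,\delta)$ be compact and connected, with non-empty mean convex boundary. The problem $\delta\mathbf F(dz)=f$, $z|_{\partial N}=b$, has a smooth solution in each of the following cases:
\begin{itemize}
\item[(i)] $b$ is smooth, and $f(x,z,dz)$ is smooth and bounded, vanishes for $p\geq1$, and satisfies $zf\geq0$ for large $|z|$;
\item[(ii)] $f=\bar h(x)+tz$ and $b=-\bar h/t$, where $\bar h$ is smooth and $t>0$.
\end{itemize}
In case {\rm(i)}, $|dz|$ is bounded on each interior ball in terms of the geometry and $\sup|z|$ on a larger ball.
\end{lemma}
\begin{proof}
Multiply $b$ by a parameter in $[0,1]$, and do the same to $f$ in case (i) and to $\bar h$ in case (ii). By the Leray--Schauder theorem and the H\"older gradient estimates \cite[Chapters 11 and 13]{GT}, it suffices to bound the solutions in $C^1$.

The maximum principle bounds $|z|$. Extend $b$ smoothly, by $-\bar h/t$ in case (ii), and let $d$ be the distance to $\partial N$. By strict mean convexity, $b\pm\beta d$ are barriers on a fixed collar when $\beta$ is large. This bounds $|dz|$ on $\partial N$.

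Where $p>3$, the graph of $z$ has prescribed weighted mean curvature, which is bounded and nondecreasing in $z$. Vertical translation shows that $w=(1+|dz|^2)^{-1/2}$ satisfies
$$
\Delta w\leq C'(w+|\nabla w|),\qquad|\Delta z|\leq C'
$$
on the graph, with $C'$ depending on the data. At an interior maximum of $e^{\beta z}/w$ with $p>3$, these inequalities give $\beta^2\leq C''(1+\beta)$. This is false for large $\beta$, which proves the global gradient bound. The interior bound is Korevaar's localization \cite{Korevaar} of this argument. It uses the equation only at a point of large slope, where $f=0$.
\end{proof}

\begin{lemma}\label{Lem: exterior}
Let $n$ be large in terms of $k$. Equations \eqref{Eq: z} and \eqref{Eq: u} have smooth solutions which equal $1$ on the boundary and satisfy \eqref{Eq: z decay} and \eqref{Eq: u decay}. The constants in these estimates, and the radius beyond which they hold, depend only on $n$, $k$ and the bounds in \eqref{Eq: decay}.
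\end{lemma}
\begin{proof}
We argue by induction on $a$, and then on $i$. Denote the unknown by $z$ and its model by $z^0$. In \eqref{Eq: z} we divide both by $K$. In \eqref{Eq: u} we choose linear coordinates in which the limit of $g^{(i-1)}$ is Euclidean. In both cases $|dz^0|\leq1$, and the metric and the weight satisfy \eqref{Eq: decay}.

{\it Step 1. Barriers.} For $\rho\geq t$ define $b_t>0$ by $b_t(\infty)=0$ and $b_t'=-\mathsf q$, where
$$
\frac{c\,\mathsf q^2}{1+c\,\mathsf q^2}=\Big(\frac t\rho\Big)^{3n/2}
$$
and $c$ is a small absolute constant. Then $b_t'(t)=-\infty$ and
$$
b_t''=\frac{3n}{4}(1+c\,\mathsf q^2)\frac{\mathsf q}{\rho},\qquad b_t\leq\frac{2\mathsf q\rho}{n},\qquad b_t\leq\frac{C\rho}{n},\qquad\mathsf q\geq\Big(\frac t\rho\Big)^{3n/4}.
$$
We claim that for all large $t$, $z^0+b_t$ is a strict supersolution and $z^0-b_t$ is a strict subsolution on $\{\rho>t\}$. The two cases are symmetric, so we treat the first.

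Evaluate $\mathsf a$ at $z^0+b_t$. Since $|dz^0|\leq1$, we have
$$
\mathsf a(d\rho,d\rho)\leq\min\{1,C/(1+\mathsf q^2)\}\,|d\rho|^2 .
$$
Choose $c$ so that the product of this minimum and $1+c\,\mathsf q^2$ is at most $1.1$. Also $\mathsf a^{ij}\nabla_i\nabla_j\rho\geq(n-3)/\rho$ far out. Hence
\begin{equation}\label{Eq: barrier}
\mathsf a^{ij}\nabla_i\nabla_jb_t\leq-\frac{n\mathsf q}{8\rho}.
\end{equation}
The other terms involving $V$ or the Christoffel symbols are $O((1+\mathsf q)\rho^{1/2-n})$. For large $t$ they are negligible compared with $\mathsf q/\rho$, and so is any fixed $O(\rho^{-1-3n/4})$. This proves the claim for \eqref{Eq: u}.

For \eqref{Eq: z}, the term $\mathsf a^{ij}\partial_i\partial_jz^0$ and the source are both at most $Cn^{3/4}/\rho$ after division by $K$. The source vanishes unless $F(p)/p=1$. So \eqref{Eq: barrier} dominates them where $\mathsf q\geq\frac14$. Where $\mathsf q\leq\frac14$ we have $p\leq\frac12$, so the operator is linear and $\chi=1$. By Lemma \ref{Lem: model}(ii), and by \eqref{Eq: z decay} for $r$ when $a\geq1$, the source then differs from $\Delta_{euc}z^0$ by at most
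$$
\frac{Cn\,b_t}{\rho^2}+O(\rho^{-1-3n/4})\leq\frac{C\mathsf q}{\rho}+O(\rho^{-1-3n/4}).
$$
Again \eqref{Eq: barrier} dominates. The claim therefore holds for all $t\geq t_0$, with $t_0$ independent of $\varepsilon$.

{\it Step 2. Existence.} Use Lemma \ref{Lem: Dirichlet} to solve the equation on the part of the manifold inside $\{\rho=T\}$, with $z=z^0$ on that sphere. The inequality $|z-z^0|<b_t$ on $\{t\leq\rho\leq T\}$ holds for $t=T$.

Decrease $t$ to $t_0$. A first contact cannot occur on $\{\rho=T\}$, because $b_t>0$. It cannot occur on $\{\rho=t\}$, because $b_t'=-\infty$ there. It cannot occur in between, by Step 1. So $|z-z^0|<b_{t_0}$ on $\{t_0\leq\rho\leq T\}$. The maximum principle bounds $z$ on the remaining compact part. The estimates in Lemma \ref{Lem: Dirichlet} now allow us to let $T\to\infty$ along a sequence.

{\it Step 3. Decay.} We have $z-z^0=O(\rho^{1-3n/4})$. Rescale large annuli to unit size. The interior gradient bound makes the equation uniformly elliptic there, so the rescaled solutions are bounded in $C^{1,\alpha}$ and converge to $z^0$ in $C^1$. Schauder estimates for the difference give $z-z^0=O_\infty(\rho^{1-3n/4})$, which is \eqref{Eq: z decay}.

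For \eqref{Eq: u}, it follows that a constant coefficient elliptic operator maps $z-z^0$ to $O_\infty(\rho^{1/2-n})$. Comparison with $\rho^{5/2-n}$, in coordinates where this operator is the Laplacian, gives \eqref{Eq: u decay}. In particular $g^{(i)}$ has the decay needed for the next step of the induction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKK} A. Alaee, M. Khuri and H. Kunduri, \emph{A comparison theorem for the mass of ALE and ALF toric 4-manifolds}, arXiv:2605.12352.

\bibitem{AR} V. Apostolov and Y. Rollin, \emph{ALE scalar-flat K\"ahler metrics on non-compact weighted projective spaces}, arXiv:1510.02226.

\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. \textbf{97} (1989), 313--349.

\bibitem{Baer} C. B\"ar, \emph{Upper bound for the total mean curvature of spin fill-ins}, arXiv:2601.06713.

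\bibitem{BHHSZ} Y. Bi, T. Hao, S. He, Y. Shi and J. Zhu, \emph{A proof for the Riemannian positive mass theorem up to dimension 19}, arXiv:2603.02769.

\bibitem{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, preprint, 2026.

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971), 119--128.

\bibitem{CLSZ} J. Chen, P. Liu, Y. Shi and J. Zhu, \emph{Incompressible hypersurface, positive scalar curvature and positive mass theorem}, arXiv preprint, December 2021.

\bibitem{Dahl} M. Dahl, \emph{The positive mass theorem for ALE manifolds}, Banach Center Publ. \textbf{41} (1997), 133--142.

\bibitem{FHH} G. Frenck, B. Hanke and S. Hirsch, \emph{Surgery and total mean curvature}, arXiv:2601.10617.

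\bibitem{Galdi} G. P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations}, 2nd ed., Springer, 2011.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{Gromov} M. Gromov, \emph{Metric inequalities with scalar curvature}, Geom. Funct. Anal. \textbf{28} (2018), 645--726.

\bibitem{HP} S. W. Hawking and C. N. Pope, \emph{Symmetry breaking by instantons in supergravity}, Nuclear Phys. B \textbf{146} (1978), 381--392.

\bibitem{HL} H.-J. Hein and C. LeBrun, \emph{Mass in K\"ahler geometry}, Comm. Math. Phys. \textbf{347} (2016), 183--221.

\bibitem{Korevaar} N. Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. \textbf{45}, Part 2 (1986), 81--89.

\bibitem{LeBrun} C. LeBrun, \emph{Counter-examples to the generalized positive action conjecture}, Comm. Math. Phys. \textbf{118} (1988), 591--596.

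\bibitem{LUY} M. Lesourd, R. Unger and S.-T. Yau, \emph{The positive mass theorem with arbitrary ends}, J. Differential Geom. \textbf{128} (2024), 257--293.

\bibitem{Lohkamp} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. \textbf{313} (1999), 385--407.

\bibitem{MM} C. Mantoulidis and P. Miao, \emph{Total mean curvature, scalar curvature, and a variational analog of Brown--York mass}, Comm. Math. Phys. \textbf{352} (2017), 703--718.

\bibitem{Miao} P. Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002), 1163--1182.

\bibitem{OAI} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{SY79} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. \textbf{65} (1979), 45--76.

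\bibitem{SY81b} R. Schoen and S.-T. Yau, \emph{The energy and the linear momentum of space-times in general relativity}, Comm. Math. Phys. \textbf{79} (1981), 47--51.

\bibitem{SY81} R. Schoen and S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

\bibitem{SY17} R. Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, arXiv:1704.05490.

\bibitem{ST} Y. Shi and L.-F. Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. \textbf{62} (2002), 79--125.

\bibitem{WZ} G. Wang and Y. Zhang, \emph{Stability of the Riemannian positive mass theorem in all dimensions}, arXiv:2609.01540.

\bibitem{Witten} E. Witten, \emph{A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381--402.

\bibitem{Zhu} J. Zhu, \emph{Positive mass theorem with arbitrary ends and its application}, arXiv:2204.05491.

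\end{thebibliography}

\end{document}
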